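\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ren}{\mathbb{R}^N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\textbf{The free boundary of the\\ fractional porous medium flow}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the boundary of the support of an arbitrary bounded weak energy solution of
$$
u_t=\nabla\cdot(u\nabla(-\Delta)^{-s}u),\qquad x\in\ren,\ N\ge2 .
$$
For every $0<s<1$, under a mild nondegeneracy condition on the data, this free boundary has Minkowski dimension less than $N$ at every positive time, and the volume of the support obeys an exact law. For $s\le 2/(N+4)$ and all bounded compactly supported data we prove a nonlocal version of the Caffarelli--Friedman theorem: apart from its waiting part, the free boundary is a H\"older graph in Lagrangian coordinates. In that range we also determine the waiting time up to a constant factor.
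\end{abstract}

\section{Introduction}

Our subject is the interface between gas and vacuum in the model
\begin{equation}\label{eq}
u_t=\nabla\cdot(u\nabla p),\qquad p=(-\Delta)^{-s}u,\qquad 0<s<1,
\end{equation}
posed in $\ren$, $N\ge2$. The density $u\ge0$ is carried by the Darcy velocity $-\nabla p$, and the pressure is a Riesz potential of the density. Caffarelli and V\'azquez \cite{CV} constructed weak solutions and proved that they propagate with finite speed; see also \cite{Im}. Caffarelli, Soria and V\'azquez \cite{CSV} proved boundedness and H\"older continuity, the exponent $s=1/2$ being treated in \cite{CV2}. Explicit self-similar solutions are given in \cite{BIK}, and local classical solutions in \cite{CJ}.

A compactly supported solution therefore has a free boundary, on which it vanishes continuously. For the local equation, $s=0$, the next step was taken by Caffarelli and Friedman \cite{CF}. They showed that a free boundary point either has been waiting since the initial time, or belongs to a H\"older continuous graph. Their proof uses the comparison principle and the Aronson--B\'enilan estimate \cite{AB}. Kim and Zhang \cite{KZ} extended the theory to equations with a given smooth drift by working along streamlines.

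We know of no published result on the size or the regularity of the free boundary of a general solution of \eqref{eq}. The classical arguments do not apply. There is no comparison principle. A light portion of gas can be pushed around by a heavier one far away, so the support need not increase. The drift is created by the solution and is not Lipschitz up to the interface. Finally, uniqueness is listed as open in \cite{StTV}, so a property of one approximation scheme need not be shared by all solutions.

\medskip\noindent{\bf Mathematical results.}
We follow the particles of the \emph{vacuum}, where the velocity is smooth and $\Delta p>0$. The following statements hold for every bounded weak energy solution with compactly supported data.

\smallskip
a) For all $0<s<1$, a vacuum particle survives for a time at least $c/\Delta p$. It can reach the gas only when the volume element around it has collapsed to zero (Proposition \ref{prop.life}).

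b) For all $0<s<1$, if $u_0>0$ almost everywhere on its support, the free boundary has measure zero at every time, and the volume of the support grows at the exact rate $\int_{\rm vacuum}\Delta p$. Under a quantitative form of the hypothesis, the free boundary has Minkowski dimension less than $N$ at every time (Theorem \ref{th.size}).

c) For $0<s\le2/(N+4)$, every vacuum particle is absorbed after a time comparable to $1/\Delta p$, and the absorption time is a H\"older function of the initial position. The free boundary consists of the absorption points and of curves that have been waiting since $t=0$ (Theorem \ref{th.holder}).

d) In the same range, the waiting time at an accessible point $a$ of the initial boundary is comparable to the reciprocal of $\int u_0(y)|y-a|^{-N-2+2s}dy$ (Corollary \ref{cor.wait}).

\smallskip
We have not been able to prove c) and d) for larger $s$. The restriction enters through a single inequality, Lemma \ref{lem.ric}.

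Several of the tools have precedents. Our barriers are a weak form of the true supersolutions of \cite{CV}, obtained with the logarithmic test function of \cite{CSV}. Lemma \ref{lem.growth} uses a nonlinear maximum principle in the spirit of \cite{CoV}. Singular moments were used to bound waiting times for local equations in \cite{CS,Fi}. Two ingredients appear to be new. One is the comparison of two volume balances in Section \ref{sec.size}. The other is a Riccati inequality for $\Delta p$ along vacuum streamlines, which plays the part that the Aronson--B\'enilan estimate has in \cite{CF}.

\medskip\noindent{\bf Notations.}
We put
$$
r=1-s,\qquad m=N+2r,\qquad k=N/m<1 .
$$
Then $p=L*u$, where $L$ is a positive multiple of $|y|^{2-m}$. For $y\ne0$,
$$
\Delta L=K,\qquad \nabla L=-\frac{yK}{2r},\qquad
K(y)=c_K|y|^{-m},\quad c_K=\frac{4^r\Gamma(m/2)}{\pi^{N/2}|\Gamma(-r)|}.
$$
The bilinear form of $(-\Delta)^r$ is
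$$
\cB(f,g)=\frac12\iint(f(x)-f(y))(g(x)-g(y))K(x-y)\,dxdy ,
$$
so that $\int f\Delta p=-\cB(f,u)$. We write $\Sigma_t$ for the support of $u(t)$, $V_t$ for its complement, $\cF_t=\partial V_t$, and $d(x,t)=\dist(x,\Sigma_t)$. The vacuum is $\cV=\{(x,t):t\ge0,\ x\in V_t\}$ and the free boundary is $\cF=\partial\cV\cap\{t>0\}$. We set
$$
w(x,t)=\int K(y-x)u(y,t)\,dy,\qquad w_0=w(\cdot,0).
$$
In the vacuum, $w=\Delta p$. Unless we say otherwise, $c$ and $C$ denote positive constants depending only on $N$ and $s$.

\section{Preliminaries. Energy identities and barriers}

Throughout the paper $u_0\ge0$ is bounded, compactly supported and not identically zero.

\medskip\noindent{\bf Definition.} {\sl A solution is a bounded nonnegative function
$$
u\in C([0,\infty);L^1(\ren))\cap L^2_{loc}([0,\infty);H^r(\ren)),\qquad u(0)=u_0,
$$
that satisfies \eqref{eq} in the sense of distributions.}

\medskip
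Solutions exist by \cite[Theorem 4.1]{CV}. Since $|\xi|^{1-2s}$ is locally square integrable, $\nabla p\in L^2_{loc}([0,\infty);H^s)$. Thus $u\nabla p$ is integrable on bounded time intervals. Bounded test functions with bounded first derivatives are therefore admissible, and mass is conserved.

We first check that every solution satisfies the energy identities.

\begin{lem}\label{lem.energy}
Let $\beta\in C^{1,1}_{loc}[0,\infty)$ and $G(\sigma)=\sigma\beta'(\sigma)-\beta(\sigma)$. Let $\Phi>0$ be locally Lipschitz in $\ren\times[t_0,t_1]$. Assume either that $\Phi\equiv1$ and $\beta(0)=0$, or that $\beta=0$ on $[0,1]$ and $\Phi\ge\|u\|_\infty$ for large $|x|$. Then $\int\Phi\beta(u/\Phi)\,dx$ is absolutely continuous in $t$ and, with $G=G(u/\Phi)$,
\begin{equation}\label{energy}
\frac d{dt}\int\Phi\,\beta(u/\Phi)\,dx=-\cB(\Phi G,u)+\int G\,(\nabla\Phi\cdot\nabla p-\Phi_t)\,dx .
\end{equation}
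\end{lem}

\begin{proof}
We use the commutator argument of \cite{CET}. Let the subscript $\ve$ denote convolution in $x$ with a standard mollifier $\varrho_\ve$. Then $\partial_tu_\ve=\nabla\cdot(u_\ve\nabla p_\ve+R_\ve)$, where
$$
R_\ve(x)=\int\varrho_\ve(z)\,(u(x-z)-u_\ve(x))\,(\nabla p(x-z)-\nabla p(x))\,dz .
$$
As $u$ is bounded and $\nabla p\in L^2_tH^s$, we have $\|R_\ve\|_{L^2_{x,t}}=o(\ve^s)$. Also $\|\nabla u_\ve\|_{L^2_{x,t}}=O(\ve^{-s})$. Multiplying by $\beta'(u_\ve/\Phi)$ gives \eqref{energy} for $u_\ve,p_\ve$, with the extra term $-\int R_\ve\cdot\nabla[\beta'(u_\ve/\Phi)]$. The time integral of this term tends to zero. In $L^2_tH^r$, $u_\ve\to u$ strongly and $\Phi G(u_\ve/\Phi)\to\Phi G(u/\Phi)$ weakly, so we may pass to the limit.
\end{proof}

In particular our solutions are bounded weak energy solutions in the sense of \cite{CSV}. The next result is used only in Theorem \ref{th.size}, to pass from level sets of $u$ to $\cF_t$.

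\begin{thm}[\cite{CSV,CV2}]\label{th.csv}
Bounded nonnegative weak energy solutions are locally $C^\alpha$ for $t>0$, with $\alpha=\alpha(N,s)>0$.
\end{thm}

\noindent{\bf Barriers.}
Let $\Phi>0$ be locally Lipschitz in $\ren\times[t_0,t_1]$, with $\Phi\ge\|u\|_\infty$ for large $|x|$. Assume that $D_x^2\Phi$ is bounded within a fixed distance of the set $\{u>\Phi\}$. Put
$$
e=(u-\Phi)_+,\qquad f=u-e=\min\{u,\Phi\}.
$$
At a point $x$ where $u>\Phi$, the function $\Phi$ touches $f$ from above. There we define
$$
\cE(x)=\limsup_{\delta\to0}\int_{|z|>\delta}K(z)\Big[\Phi(x)\big(f(x+z)-f(x)\big)+\frac{z\cdot\nabla\Phi(x)}{2r}f(x+z)\Big]dz .
$$
Formally this is $\Phi\,\Delta(L*f)+\nabla\Phi\cdot\nabla(L*f)$. On any annulus centered at $z=0$ we may, by oddness, replace the bracket by
\begin{equation}\label{bracket}
\Big(\Phi(x)+\frac{z\cdot\nabla\Phi(x)}{2r}\Big)\big(f(x+z)-\Phi(x)\big).
\end{equation}
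Suppose that $\ell|\nabla\Phi(x)|\le2r\Phi(x)$ and that $|D^2\Phi|\le D$ in $B_\ell(x)$. For $|z|<\ell$ the first factor in \eqref{bracket} is nonnegative, so we may replace $f(x+z)$ by $\Phi(x+z)$ and expand. The region $\delta<|z|<\ell$ then contributes at most
\begin{equation}\label{near}
C\ell^{2s}\big(D\,\Phi(x)+|\nabla\Phi(x)|^2\big).
\end{equation}

\begin{lem}\label{lem.barrier}
Assume that $u(t_0)\le\Phi(t_0)$, and that $\cE\le\Phi_t+C'\|e(t)\|_{L^2}$ almost everywhere on $\{u>\Phi\}$, for some constant $C'$. Then $u\le\Phi$ for $t_0\le t\le t_1$.
\end{lem}

\begin{proof}
Here constants may depend on $u$ and $\Phi$. Take $\beta(\sigma)=\sigma\log\sigma-\sigma+1$ for $\sigma\ge1$ and $\beta=0$ on $[0,1]$. Then $\Phi G=e$, and $H=\int\Phi\beta(u/\Phi)\ge c\|e\|_{L^2}^2$. Split $u=f+e$ on the right of \eqref{energy}.

Since $f\in H^r\cap L^1$, the terms linear in $f$ are the limit of the truncated integrals defining $\cE$, integrated against $e/\Phi$. Those truncated integrals are bounded above, by \eqref{near}, so Fatou's lemma applies. Since $e$ has bounded support, $\|\nabla L*e\|_{L^2}\le C\|e\|_{H^r}$. Hence
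$$
H'\le\int\frac e\Phi(\cE-\Phi_t)\,dx-\cB(e,e)+C\|e\|_{L^2}\|e\|_{H^r}\le C\|e\|_{L^2}^2\le CH .
$$
As $H(t_0)=0$, we get $H\equiv0$.
\end{proof}

\section{Streamlines in the vacuum}

In this section $0<s<1$.

\subsection{Local persistence of the vacuum}

The first lemma says that, in a suitable moving frame, an empty ball stays empty for a while, both forward and backward in time.

\begin{lem}\label{lem.persist}
Let $X$ be a $C^1$ curve on a compact interval $J$, let $\rho>0$, and put
$$
b(x,t)=\dot X(t)+\int_{|x'-X(t)|>2\rho}\nabla L(x-x')\,u(x',t)\,dx' .
$$
Assume that for $t\in J$
\begin{equation}\label{hyp}
\begin{array}{ll}
u\le A(t)\rho^{2r}&\text{in }B_{2\rho}(X(t)),\\[3pt]
|b|\le A(t)\rho,\quad|\nabla\cdot b|\le A(t)&\text{in }B_\rho(X(t)),
\end{array}
\end{equation}
and that $\int_JA\le c_1$, a small constant depending on $N,s$. Let $t_0\in J$ and suppose $u(t_0)=0$ in $B_\rho(X(t_0))$. Then $u(t)=0$ in $B_{\rho/4}(X(t))$ for all $t\le t_0$ in $J$. If $A$ is constant, the same holds for $t\ge t_0$.
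\end{lem}

\begin{proof}
By scaling we take $\rho=1$. We write $y=x-X(t)$.

\smallskip\noindent$\bullet$ {\sl Backward in time.} Let $\psi=F(R(t)-|y|^2)$, where
$$
F(\sigma)=\sigma_+^3,\qquad R(t)=\frac12-C_1\int_t^{t_0}A .
$$
Denote by $F_y'$ the value of $F'$ at $R-|y|^2$. It is a nonincreasing function of $|y|$, so
\begin{align*}
(\nabla\psi(y)-\nabla\psi(y'))\cdot(y-y')
&=-(F_y'+F_{y'}')|y-y'|^2-(F_y'-F_{y'}')(|y|^2-|y'|^2)\\
&\ge-(F_y'+F_{y'}')|y-y'|^2 .
\end{align*}
We test the equation with $\psi$ and symmetrize the interaction of the mass in $B_2$ with itself:
\begin{align*}
\frac d{dt}\int u\psi={}&\int uF_y'\,(\dot R+2y\cdot b)\,dy\\
&+\frac1{4r}\iint_{B_2\times B_2}(\nabla\psi(y)-\nabla\psi(y'))\cdot(y-y')\,K(y-y')\,u(y)u(y')\,dydy' .
\end{align*}
Since $|z|^2K(z)$ is locally integrable, the right side is at least $(\dot R-CA)\int uF_y'$. This is nonnegative if $C_1$ is large. So $\int u\psi$ is nondecreasing, and it vanishes at $t_0$. It therefore vanishes earlier, and $R\ge1/4$ on $J$ if $c_1\le1/(4C_1)$.

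\smallskip\noindent$\bullet$ {\sl Forward in time.} By scaling and translation, $A=1$ and $t_0=0$. For $0\le t\le1/(4C_1)$ let
$$
h=\big(|y|-\tfrac12+C_1t\big)_+,\qquad
\Phi=16\,(h^2+\ve^2e^{C_1t})+\|u\|_\infty(|y|-1)_+ .
$$
Then $u\le\Phi$ at $t=0$. At a point where $u>\Phi$ we have $\Phi<1$, $h<1/4$ and $|y|<3/4$. Also $|\nabla\Phi|=32h\le8\sqrt\Phi$ there. We estimate $\cE$ at such a point, with $\ell=r\sqrt\Phi/4$.

By \eqref{near}, the region $|z|<\ell$ contributes at most $C\Phi$. For $|z|>\ell$ we drop the negative term containing $f(x)$. If $|z|>\ell$ and $y+z\in B_2$, then $0\le f(x+z)\le C|z|^2$, so this region contributes at most $C(\Phi+|\nabla\Phi|)$. Outside $B_2$ we have $f=u$, and the contribution is $\Phi\nabla\cdot b+\nabla\Phi\cdot(b-\dot X)$. Therefore
$$
\cE\le C(h+\ve^2e^{C_1t})-\nabla\Phi\cdot\dot X,\qquad
\Phi_t=C_1(32h+16\ve^2e^{C_1t})-\nabla\Phi\cdot\dot X .
$$
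For $C_1$ large, Lemma \ref{lem.barrier} gives $u\le\Phi$. Now let $\ve\to0$.
\end{proof}

If $X$ is constant and $\rho\le1$, then \eqref{hyp} holds with $A=C_u\rho^{-2}$, where $C_u$ depends also on the mass and the supremum of $u$. Hence $\cV$ is relatively open in $\{t\ge0\}$. Taking $\rho=1$ and iterating, we also see that $\Sigma_t$ stays bounded on bounded time intervals.

In $\cV$, all space derivatives of $p$ exist and are continuous. A \emph{streamline} is a solution of $\dot X=-\nabla p(X,t)$ whose graph lies in $\cV$. Along a streamline we abbreviate $w(t)=w(X(t),t)$ and $d(t)=d(X(t),t)$. For $a\in V_0$, let $X(t,a)$, $0\le t<T(a)$, be the maximal streamline starting at $a$. We call $T(a)\in(0,\infty]$ its \emph{absorption time}. By Liouville's formula,
\begin{equation}\label{jac}
\det D_aX(t,a)=e^{-S(t,a)},\qquad S(t,a)=\int_0^tw(X(\tau,a),\tau)\,d\tau .
\end{equation}

\subsection{Growth away from a streamline}

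The single number $w(t)$ controls the density at all distances from $X(t)$.

\begin{lem}\label{lem.growth}
Let $X$ be a streamline on $[t_0,t_1]$ along which $w\le A$. Then, for $t_0<t\le t_1$ and almost every $x$,
\begin{equation}\label{growth}
u(x,t)\le M(t)\,|x-X(t)|^{2r},\qquad M(t)=C_0A\big(1+(A(t-t_0))^{-k}\big).
\end{equation}
Moreover, \eqref{hyp} holds for every $\rho>0$ with $CM(t)$ in place of $A(t)$.
\end{lem}

\begin{proof}
Choose $\delta>0$ so that $u=0$ in $B_{4\delta}(X(t))$ for $t_0\le t\le t_1$. With $y=x-X(t)$, let $\Phi=M(t)\max\{|y|,\delta\}^{2r}$. For $t$ close to $t_0$ we have $\Phi\ge\|u\|_\infty$, and we start from such a time. Consider a point where $u>\Phi$. There $\rho:=|y|\ge4\delta$. We split the integral in $\cE$ at $|z|=\rho/2$ and at $|z|=\eta\rho$, with $\eta\le1/4$ to be chosen.

If $|y'-y|>\rho/2$, then
$$
K(y-y')\le CK(y'),\qquad|\nabla L(y-y')-\nabla L(-y')|\le C\rho K(y').
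$$
If $|y'-y|\le\rho/2$, then $|\nabla L(-y')|\le C\rho K(y')$. Since $f\le u$ and $w\le A$, the region $|z|>\rho/2$ contributes at most
$$
CA\Phi+\nabla\Phi\cdot\nabla(L*f)(X).
$$
By \eqref{near}, the region $|z|<\eta\rho$ contributes at most $CM\Phi$. In the remaining annulus, the first factor in \eqref{bracket} lies between $\Phi/2$ and $3\Phi/2$, and the mass of $f$ is at most $CA\rho^m$. So the annulus contributes at most
$$
\Phi\,\big(CA\eta^{-m}-cM\eta^{-2r}\big).
$$
Take $\eta=(C_2A/M)^{1/N}$, with $C_2$ so large that the first term is at most half of the second in size. As $M\ge C_0A$, we may then fix $C_0$ so large that $\eta\le1/4$ and
$$
\cE-\nabla\Phi\cdot\nabla(L*f)(X)\le-c\,\Phi A\,(M/A)^{1/k}\le-\frac{k\,\Phi}{t-t_0}\le\frac{\dot M}M\,\Phi .
$$
On the other hand, $\Phi_t=(\dot M/M)\Phi+\nabla\Phi\cdot\nabla p(X)$. The difference $\nabla p(X)-\nabla(L*f)(X)=\nabla(L*e)(X)$ is bounded by a multiple of $\|e\|_{L^2}$, because $e$ is supported in a bounded set away from $X$. Lemma \ref{lem.barrier} gives \eqref{growth}.

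Finally, $\dot X=-\nabla p(X)$ gives, for $|y|<\rho$ and any $\rho>0$,
$$
b=\int_{|y'|>2\rho}(\nabla L(y-y')-\nabla L(-y'))\,u\,dy'-\int_{|y'|<2\rho}\nabla L(-y')\,u\,dy' .
$$
Hence $|b|\le C\rho w$ and $|\nabla\cdot b|\le Cw$, and \eqref{hyp} follows.
\end{proof}

\subsection{The life span of a streamline}

We test the equation with $K(x-X(t))$, modified near $X(t)$, where $u=0$. This shows that $w(t)$ is locally absolutely continuous and
\begin{equation}\label{wdot}
\dot w(t)=\cQ\big(u(X(t)+\cdot,t)\big).
\end{equation}
Here, for a function $\vp\in H^r\cap L^1$ vanishing near the origin and $P=L*\vp$,
\begin{equation}\label{Q}
\cQ(\vp)=-\int\vp\,\nabla K\cdot(\nabla P-\nabla P(0))\,dy=\frac12\iint q(y,y')\vp(y)\vp(y')\,dydy',
\end{equation}
where
$$
q=-\nabla K(y)\cdot\big(\nabla L(y')-\nabla L(y'-y)\big)-\nabla K(y')\cdot\big(\nabla L(y)-\nabla L(y-y')\big).
$$
We claim that
\begin{equation}\label{qbound}
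|q(y,y')|\le CK(y)K(y')+C|y|^{-m-2}|y-y'|^{2-m}\,\mathbf 1_{\{|y-y'|<|y|/2\}} .
\end{equation}
Near the diagonal, combine the two terms containing $\nabla L(y-y')$ and apply the mean value theorem to $\nabla K$. Away from it we may assume $|y|\le|y'|$. Then the first parenthesis in $q$ is $O(|y||y'|^{-m})$ and the second is $O(|y|^{1-m})$. This proves the claim.

\begin{prop}\label{prop.life}
Let $a\in V_0$, and consider the streamline $X(t,a)$.

{\rm(i)} For $t<\min\{T(a),t_*\}$,
\begin{equation}\label{dist}
d(t)\ge c_*\big(\min\{d(0),1\}\,e^{-S(t)}\big)^{C},
\end{equation}
where $c_*>0$ depends on $u$ and $t_*$ but not on $a$.

{\rm(ii)} If $T(a)<\infty$, then $S(t)\to\infty$ as $t\uparrow T(a)$.

{\rm(iii)} $T(a)\ge t+c_0/w(t)$ for all $t<T(a)$, with $c_0=c_0(N,s)>0$.
\end{prop}

\begin{proof}
Let $w(t_0)=A$. As long as $w\le2A$ after $t_0$, Lemma \ref{lem.growth} applies. Then \eqref{wdot} and \eqref{qbound} give $|\dot w|\le CMw$. Since $k<1$, the function $M$ is integrable at $t_0$, and for some $c_0\in(0,1)$ we obtain
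\begin{equation}\label{slow}
\tfrac12w(t_0)\le w(t)\le2w(t_0)\qquad\text{if }\ t_0\le t\le t_0+c_0/w(t_0),\quad t<T(a).
\end{equation}

To prove (i), let $\rho=\min\{d(0),1\}$. By Lemma \ref{lem.persist} with a fixed center, $u=0$ in $B_{\rho/4}(a)$ up to a time of order $\rho^2$. During that time the velocity in $B_{\rho/8}(a)$ is at most $C_u/\rho$. So $d\ge\rho/8$ on $[0,t_1]$, with $t_1=c_u\rho^2$ and $c_u>0$ depending on $u$. Define inductively
$$
A_j=w(t_j)+1/t_j,\qquad t_{j+1}=t_j+c_2/A_j ,
$$
with $c_2\le c_0/4$ small, for as long as $t_j<T(a)$.

We have $w\le4A_j$ for $|t-t_j|\le c_0/(4A_j)$, $t<T(a)$. For $t\ge t_j$ this is \eqref{slow}. If it failed for some $t<t_j$, there would be a time $t_0<t_j$ in that range with $w(t_0)=4A_j$, and \eqref{slow} would give $w(t_j)\ge2A_j$, which is false.

Lemma \ref{lem.growth}, started at $t_j-c_0/(4A_j)$, now shows that \eqref{hyp} holds on $[t_j,t_{j+1}]$ with the constant $CA_j$. If $c_2$ is small, Lemma \ref{lem.persist} gives $d\ge d(t_j)/4$ on that interval, up to time $T(a)$. By \eqref{slow}, each completed step adds at least $c_2/2$ to $\int(w+1/t)\,dt$. So the number of steps needed to reach a time $t>t_1$ is at most $1+C(S(t)+\log(t/t_1))$. This proves \eqref{dist}.

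If $T(a)<\infty$ and $S$ stayed bounded, then $d$ would be bounded below and the velocity would be bounded. The streamline would converge to a point of $\cV$ and could be continued. This proves (ii). Part (iii) follows from (ii) and \eqref{slow}.
\end{proof}

\section{Size of the free boundary}\label{sec.size}

Here again $0<s<1$. Let $W_t=\{X(t,a):a\in V_0,\ T(a)>t\}$. This is the open subset of $V_t$ filled by the surviving particles of the initial vacuum.

\begin{thm}\label{th.size}
Let $u$ be a solution, and assume that $u_0>0$ almost everywhere on $\Sigma_0$.

{\rm(i)} For every $t>0$ we have $u(t)>0$ almost everywhere on $\Sigma_t$. The sets $\cF_t$ and $V_t\setminus W_t$ have measure zero, and
\begin{equation}\label{volume}
|\Sigma_t|=|\Sigma_0|+\int_0^t\int_{V_\tau}\Delta p\,dx\,d\tau .
\end{equation}

{\rm(ii)} Assume in addition that, for some $\gamma\in(0,1]$, some $C'$ and all $\ve\in(0,1)$,
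\begin{equation}\label{nondeg}
|\{x\in\Sigma_0:u_0(x)<\ve\}|+|\{x\in V_0:d(x,0)<\ve\}|\le C'\ve^\gamma .
\end{equation}
Then there is $\theta=\theta(N,s)>0$ such that, for every $t>0$ and $\ve\in(0,1)$,
$$
|\{x\in\Sigma_t:u(x,t)<\ve\}|+|\{x:\dist(x,\cF_t)<\ve\}|\le C_t\,\ve^{\theta\gamma},
$$
with $C_t$ independent of $\ve$. In particular, the upper Minkowski dimension of $\cF_t$ is at most $N-\theta\gamma$.
\end{thm}

Condition \eqref{nondeg} holds, for instance, if $\Sigma_0$ is a finite union of disjoint closed Lipschitz domains, on which $u_0$ is bounded below by a multiple of some power of the distance to the boundary.

\medskip\noindent{\bf Strategy.}
We compute the volume lost by $W_t$ from the flow, and we bound the volume gained by $\{u>0\}$ from an entropy identity. The gain turns out to be at least the loss. This leaves no room between the two sets.

\subsection{The two volume balances}

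Let $\chi\ge0$ be a smooth radial cutoff, equal to $1$ on a ball $B_R$ that contains the supports up to time $t$, with $\chi=0$ outside $B_{2R}$ and $|\nabla\chi|\le C/R$. For $a\in V_0$ consider the function
$$
\tau\mapsto\chi(X(\tau,a))\,e^{-S(\tau,a)},
$$
extended by zero for $\tau\ge T(a)$. By Proposition \ref{prop.life}(ii) it has no jump at $T(a)$. Before that time its derivative is $-(\chi w+\nabla\chi\cdot\nabla p)e^{-S}$. We integrate in $\tau$ and $a$ and use \eqref{jac}:
$$
\int_{V_0}\chi\,dx-\int_{W_t}\chi\,dx=\int_0^t\int_{W_\tau}(\chi w+\nabla\chi\cdot\nabla p)\,dx\,d\tau .
$$
Thus $w$ is integrable over the bounded parts of the region. At infinity, $w=O(|x|^{-m})$ and $\nabla p=O(|x|^{1-m})$. Letting $R\to\infty$ gives
\begin{equation}\label{lagr}
|\ren\setminus W_t|=|\Sigma_0|+\int_0^t\int_{W_\tau}w\,dx\,d\tau<\infty .
\end{equation}

For the second balance we apply Lemma \ref{lem.energy} with $\Phi=1$ and
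$$
\beta(\sigma)=1-(1-\sigma/\ve)_+^2 .
$$
Then $G=-g$, where $g(\sigma)=\min\{\sigma/\ve,1\}^2$ is nondecreasing. So the integrand of $\cB(g(u),u)$ is nonnegative. We keep only the pairs of points one of which lies in $W_t$, where $u=0$:
$$
\frac d{dt}\int\beta(u)\,dx=\cB(g(u),u)\ge\int_{W_t}\int K(x-y)\,g(u(y))u(y)\,dydx\ge\int_{W_t}(w-w^\ve)\,dx .
$$
Here $w^\ve(x)=\int_{\{u<\ve\}}K(x-y)u(y)\,dy$. Integrating in time and subtracting from \eqref{lagr}, we get
$$
\int_{\ren\setminus W_t}(1-\beta(u(t)))\,dx\le\int_{\Sigma_0}(1-\beta(u_0))\,dx+\int_0^t\int_{W_\tau}w^\ve\,dx\,d\tau .
$$
Since $1-\beta(\sigma)\ge1/4$ for $\sigma\le\ve/2$, this implies
\begin{equation}\label{key}
\tfrac14\,|\{x\notin W_t:u(x,t)\le\ve/2\}|\le|\{x\in\Sigma_0:u_0<\ve\}|+\int_0^t\int_{W_\tau}w^\ve\,dx\,d\tau .
\end{equation}

\subsection{End of proof of the theorem}

(i) In the vacuum $w^\ve\le\min\{w,C\ve d^{-2r}\}$. By \eqref{lagr} and dominated convergence, the right side of \eqref{key} tends to zero with $\ve$. So $u(t)>0$ almost everywhere outside $W_t$. This gives the assertions about $\Sigma_t$ and $V_t\setminus W_t$, and turns \eqref{lagr} into \eqref{volume}. By Theorem \ref{th.csv}, $u(t)=0$ on $\cF_t\subset\Sigma_t$. Hence $|\cF_t|=0$.

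\smallskip
(ii) Fix $t$, and allow the constants $C_t$ to depend on $u$ and $t$. The velocity is bounded far from the support. So the streamlines that come within distance $1$ of the support up to time $t$ start in a bounded set.

By \eqref{dist}, there is $\theta_1=\theta_1(N,s)>0$ with the following property. If $\delta$ is small, $\tau\le t$ and $d(X(\tau,a),\tau)<\delta$, then
$$
d(a,0)<\delta^{\theta_1}\qquad\text{or}\qquad e^{-S(\tau,a)}<\delta^{\theta_1}.
$$
In the variables $(a,\tau)$ we have $dx=e^{-S}da$ and $w\,dx\,d\tau=e^{-S}dS\,da$. By \eqref{nondeg}, the first alternative concerns a set of labels of measure at most $C'\delta^{\theta_1\gamma}$. Under the second, each label contributes at most $\delta^{\theta_1}$. Therefore
\begin{equation}\label{layer}
|\{x\in W_t:d(x,t)<\delta\}|+\int_0^t\int_{W_\tau\cap\{d<\delta\}}w\,dx\,d\tau\le C_t\,\delta^{\theta_1\gamma}.
\end{equation}
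Outside this layer, Fubini's theorem gives
$$
\int_{\{d\ge\delta\}}w^\ve\,dx\le\ve\,|\Sigma_\tau|\int_{|z|\ge\delta}K(z)\,dz\le C_t\,\ve\,\delta^{-2r}.
$$
We take $\delta=\ve^{1/4}$ in these two estimates and insert them in \eqref{key}. The result is
$$
|\{x\in\Sigma_t:u(x,t)\le\ve/2\}|\le C_t\,\ve^{\theta_1\gamma/4}.
$$
Finally, a point within distance $\ve$ of $\cF_t$ either lies in $V_t$ and has $d<\ve$, or lies in $\Sigma_t$ and has $u\le C_t\ve^\alpha$, by Theorem \ref{th.csv}. Together with \eqref{layer} and part (i), this proves (ii) with $\theta=\alpha\theta_1/4$. \qed

\section{H\"older regularity. Main result and basic lemma}

From now on
\begin{equation}\label{range}
0<s\le\frac2{N+4}.
\end{equation}
No nondegeneracy of the data is assumed.

\begin{thm}\label{th.holder}
Let $u$ be a solution and assume \eqref{range}.

{\rm(i)} $T(a)$ is finite for every $a\in V_0$, and the map $(a,t)\mapsto(X(t,a),t)$ is a $C^1$ diffeomorphism of $\{a\in V_0,\ 0\le t<T(a)\}$ onto $\cV$. Moreover,
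\begin{equation}\label{twosided}
\frac{c_0}{T(a)-t}\le\Delta p(X(t,a),t)\le\frac{2k}{T(a)-t}.
\end{equation}

{\rm(ii)} The limit $Z(a)=\lim_{t\uparrow T(a)}X(t,a)$ exists. The functions $T$ and $Z$ are locally H\"older continuous in $V_0$, with an exponent depending only on $N$ and $s$.

{\rm(iii)} Every point $(Z(a),T(a))$ belongs to $\cF$. Any other point $(x_0,t_0)\in\cF$ is a waiting point: there is a continuous curve $x(t)$, $0\le t\le t_0$, such that
$$
x(t_0)=x_0,\qquad x(t)\in\cF_t\ \text{ for }0\le t<t_0,\qquad w_0(x(0))\le2k/t_0 .
$$
\end{thm}

If $\Sigma_0$ has diameter $D$, then $w_0\ge c_KD^{-m}\|u_0\|_{L^1}$ on $\cF_0$. So there are no waiting points after time $2kD^m/(c_K\|u_0\|_{L^1})$. From then on the whole free boundary is the image, under the flow, of the H\"older graph $t=T(a)$.

A point of the interface can be carried along by the flow while it waits. We therefore define the \emph{waiting time} at $a\in\cF_0$ as the survival time of the adjacent vacuum,
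$$
T_*(a)=\limsup_{V_0\ni a'\to a}T(a').
$$
We call $a$ \emph{accessible} if there are points $a_j\to a$ in $V_0$ with $\inf_j d(a_j,0)/|a_j-a|>0$. An exterior cone at $a$ is enough.

\begin{cor}\label{cor.wait}
Assume \eqref{range}. For every $a\in\cF_0$ we have $T_*(a)\le2k/w_0(a)$. If $a$ is accessible, then also $T_*(a)\ge c_0/w_0(a)$. Thus an accessible point has a positive waiting time if and only if
$$
\int\frac{u_0(y)}{|y-a|^{N+2-2s}}\,dy<\infty .
$$
\end{cor}

For the local equation the corresponding criterion involves the supremum over $\rho$ of $\rho^{-N-2}\int_{B_\rho(a)}u_0$; see \cite{Al,CS}. Here the supremum becomes a sum over dyadic scales. In particular, data that vanish at a smooth boundary exactly like the distance to the critical power $2-2s$ do not wait, in contrast with quadratic data when $s=0$.

The theorem rests on the following inequality, in which $\vp$ may change sign.

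\begin{lem}\label{lem.ric}
Assume \eqref{range}. If $\vp\in H^r\cap L^1$ vanishes near the origin, then
$$
\cQ(\vp)\ge\frac1{2k}\Big(\int K\vp\,dy\Big)^2 .
$$
Consequently, along every streamline,
\begin{equation}\label{ric}
\dot w\ge\frac{w^2}{2k}.
\end{equation}
\end{lem}

\section{The Riccati inequality. Proof of Lemma \ref{lem.ric}}

Inequality \eqref{ric} follows from the first assertion and \eqref{wdot}. To prove that assertion we diagonalize $\cQ$ by spherical harmonics and the Mellin transform.

\subsection{Reduction to one harmonic}

By \eqref{qbound}, $\cQ$ is continuous in the norm of $L^1\cap L^2$ on functions that vanish in a fixed ball. So we may assume that $\vp$ is a finite sum of terms $f(\rho)Y(y/\rho)$, $\rho=|y|$. Here $f\in C_c^\infty(0,\infty)$ is real, and $Y$ runs through an orthonormal basis of real spherical harmonics. We have
$$
\cQ(\vp)=m\int\vp\,K\;\frac{y\cdot(\nabla P-\nabla P(0))}{|y|^2}\,dy .
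$$
The potential of $fY$ has the form $g(\rho)Y$. For this potential, $y\cdot\nabla P(0)$ equals $g'(0)\rho Y$ if $Y$ has degree one, and is zero otherwise. Hence different harmonics do not interact in $\cQ$. Only the constant harmonic contributes to $\int K\vp$. So it suffices to treat $\vp=fY$, with $Y$ of degree $\ell\ge0$.

\subsection{The Mellin symbol}

The function $F(\zeta)=\int_0^\infty f(\rho)\rho^{2s-\zeta}\,d\rho/\rho$ is entire and decays rapidly in vertical strips. The classical formula for the Riesz potential in Mellin variables, see \cite[Proposition 2]{DKK}, reads
$$
g(\rho)=\frac1{2\pi i}\int\sigma(\zeta)F(\zeta)\rho^\zeta\,d\zeta,\qquad
\sigma(\zeta)=4^{-s}\,\frac{\Gamma\big(\frac{N+\ell+\zeta}2-s\big)\,\Gamma\big(\frac{\ell-\zeta}2\big)}{\Gamma\big(\frac{N+\ell+\zeta}2\big)\,\Gamma\big(\frac{\ell-\zeta}2+s\big)} ,
$$
on any vertical line with $2s-N<\re\zeta<0$.

The function $\rho g'(\rho)$ is given by the same integral with $\zeta\sigma$ in place of $\sigma$. We move the line to $\re\zeta=2-\ve$. The only pole of $\zeta\sigma$ that can be crossed is $\zeta=1$, when $\ell=1$. Its contribution is the linear term $g'(0)\rho$, which is subtracted in $\cQ$. We multiply by $mc_Kf(\rho)\rho^{-2-2r}$ and integrate with respect to $d\rho/\rho$. Since $2s+2r=2$,
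$$
\cQ(\vp)=\frac{mc_K}{2\pi i}\int_{\re\zeta=2-\ve}\zeta\sigma(\zeta)F(\zeta)F(4-\zeta)\,d\zeta .
$$
On the line $\re\zeta=2$ we have $F(4-\zeta)=\overline{F(\zeta)}$. Letting $\ve\to0$, we obtain
\begin{equation}\label{mellin}
\cQ(\vp)=\frac{mc_K\kappa}2F(2)^2+\frac{mc_K}{2\pi}\int_{\mathbb R}\re\big[(\zeta\sigma)(2+i\tau)\big]\,|F(2+i\tau)|^2\,d\tau ,
\end{equation}
where $\kappa=\lim_{\zeta\to2}(2-\zeta)\zeta\sigma(\zeta)$.

There is a pole at $\zeta=2$ only if $\ell=0$ or $\ell=2$. For $\ell=2$ we have $\kappa>0$. For $\ell=0$,
$$
\kappa=\frac{4^r\Gamma(m/2)}{\Gamma(1+N/2)\,|\Gamma(-r)|}=\frac{c_K|\mathbb S^{N-1}|}N,\qquad
\Big(\int K\vp\Big)^2=c_K^2\,|\mathbb S^{N-1}|\,F(2)^2 .
$$
So in this case the first term of \eqref{mellin} is exactly $\frac1{2k}(\int K\vp)^2$. It remains to prove that $\re(\zeta\sigma)\ge0$ on the line $\re\zeta=2$, for every $\ell$.

\subsection{The sign of the symbol}

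By conjugation it suffices to take $\zeta=2+2i\omega$ with $\omega>0$. For real $b$ put
$$
\Pi(b)=\frac\omega{b^2+\omega^2},\qquad\Theta(b)=\sum_{j\ge0}\int_{b+j}^{b+j+s}\Pi .
$$
The imaginary part of $(\Gamma'/\Gamma)(b+i\omega)$ is $\sum_{j\ge0}\Pi(b+j)$. Hence $\Theta(b)$ is an argument of $\Gamma(b+s+i\omega)/\Gamma(b+i\omega)$. It follows that $\zeta\sigma(\zeta)$ has the argument
$$
\arctan\omega+\Theta(b_0)-\Theta(b_0+n-s),\qquad b_0=\frac\ell2-1,\quad n=\frac{N+4}2\ge3 .
$$
Since $\int_0^1\Pi=\frac\pi2-\arctan\omega$, it is enough to show that
\begin{equation}\label{goal}
0\le\Theta(b_0)-\Theta(b_0+n-s)\le\int_0^1\Pi .
\end{equation}
We have $\Theta(b)-\Theta(b+1)=\int_b^{b+s}\Pi>0$ for all $b$, and $\Theta$ is decreasing on $[0,\infty)$. So $\Theta(b_0)\ge\Theta(b_0+2)\ge\Theta(b_0+n-s)$, which is the lower bound.

For the upper bound we may replace $n-s$ by $n$. First,
$$
\Theta(b_0)-\Theta(b_0+3)=\int_E\Pi,\qquad E=\bigcup_{j=0}^2\,[b_0+j,\,b_0+j+s].
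$$
Since $2b_0$ is an integer and $s<1/2$, the map $b\mapsto|b|$ is injective on $E$ outside a finite set. The function $\Pi$ is even and decreasing on $[0,\infty)$. Therefore $\int_E\Pi\le\int_0^{3s}\Pi$.

Next, for $b\ge2$,
$$
-\Pi'(b)=\frac{2b\omega}{(b^2+\omega^2)^2}\le\frac\omega{b(b-1)+\omega^2}-\frac\omega{b(b+1)+\omega^2}.
$$
Summing this telescoping bound gives
$$
-\sum_{j\ge0}\Pi'(b+j)\le\frac\omega{b(b-1)+\omega^2}\le\Pi(1),
$$
and so $-\Theta'(b)\le s\,\Pi(1)$ for $b\ge2$. Now $b_0+3\ge2$, and $ns\le1$ by \eqref{range}. Consequently
$$
\Theta(b_0)-\Theta(b_0+n)\le\int_0^{3s}\Pi+(n-3)s\,\Pi(1)\le\int_0^{ns}\Pi\le\int_0^1\Pi .
$$
This proves \eqref{goal} and the lemma. \qed

\section{End of proof of regularity}

\noindent$\bullet$ {\sl Proof of Theorem {\rm\ref{th.holder}(i)}.}
Take the maximal streamline through any point of $\cV$, and let $t_-<t_+$ be the endpoints of its time interval. By \eqref{ric}, $w$ is increasing, and the positive function $1/w$ decreases at a rate at least $1/(2k)$. So
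$$
t_+-t\le2k/w(t).
$$
Together with Proposition \ref{prop.life}(iii), this gives \eqref{twosided} for the streamlines that start in $V_0$.

We now show that all streamlines start there. Fix $t_1\in(t_-,t_+)$ and put $A=w(t_1)$, so that $w\le A$ on $(t_-,t_1]$. Apply Lemma \ref{lem.growth} and let its initial time decrease to $t_-$. The resulting function $M$ satisfies $\int_{t_-}^{t_1}M\le C(1+At_1)$. We cut $(t_-,t_1]$ into at most $C(1+At_1)$ intervals, on each of which the backward part of Lemma \ref{lem.persist} applies. This gives
\begin{equation}\label{back}
d(t)\ge e^{-C(1+At_1)}\,d(t_1),\qquad t_-<t\le t_1 .
\end{equation}
Hence the velocity is bounded, and the streamline converges to a point of $\cV$ as $t\downarrow t_-$. By maximality, $t_-=0$ and $X(0)\in V_0$. So the flow map is onto $\cV$. It is a diffeomorphism by the theory of ordinary differential equations.

\medskip\noindent$\bullet$ {\sl Proof of {\rm(ii)}.}
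Since $2r>1$, for every $\rho>0$ we have
$$
|\dot X|\le C\rho\,w+C\|u\|_\infty\,\rho^{1-2r}.
$$
We choose $\rho^{2r}=\|u\|_\infty/w$, use \eqref{twosided}, and integrate in time:
\begin{equation}\label{equi}
|X(t,a)-X(t',a)|\le C\big(\|u\|_\infty|t-t'|\big)^{1/(2r)},\qquad t,t'<T(a).
\end{equation}
In particular $Z(a)$ exists.

Let $a$ and $a'$ lie in a compact set $E\subset V_0$, and put $\eta=|a-a'|$. By \eqref{twosided} at $t=0$, the function $T$ is bounded above and below on $E$. Write $T=T(a)$. Along the streamline from $a$, \eqref{twosided} and \eqref{dist} give
$$
e^{S(t)}\le\Big(\frac T{T-t}\Big)^{2k},\qquad d(t)\ge c_E\,(T-t)^{C}.
$$
In the ball of center $X(t,a)$ and radius $d(t)/2$ we have $|D^2p|\le Cw(t)$. So, as long as $X(t,a')$ stays in this ball,
$$
|X(t,a')-X(t,a)|\le\eta\,e^{CS(t)}\le C_E\,\eta\,(T-t)^{-C}.
$$
The exponents in the last two displays depend only on $N$ and $s$. Hence there is $\theta=\theta(N,s)>0$ such that, for small $\eta$ and $0\le t\le T-\eta^\theta$,
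$$
C_E\,\eta\,(T-t)^{-C}\le\eta^{1/2}<d(t)/2 .
$$
By continuation, the streamline from $a'$ stays in the ball up to time $T-\eta^\theta$. Thus $T(a')\ge T(a)-\eta^\theta$, and by symmetry
$$
|T(a)-T(a')|\le\eta^\theta .
$$
At time $T-\eta^\theta$ the two streamlines are within $\eta^{1/2}$ of each other, and both are absorbed within a further time $2\eta^\theta$. By \eqref{equi},
$$
|Z(a)-Z(a')|\le\eta^{1/2}+C\big(\|u\|_\infty\,\eta^\theta\big)^{1/(2r)}.
$$

\medskip\noindent$\bullet$ {\sl Proof of {\rm(iii)}.}
The point $(Z(a),T(a))$ is a limit of points of $\cV$. It is not in $\cV$, by maximality, so it belongs to $\cF$.

Conversely, let $(x_0,t_0)\in\cF$. By (i), it is the limit of points $(X(t_j,a_j),t_j)$ with $t_j<T(a_j)$. By \eqref{equi} we may pass to a subsequence such that $a_j\to a$ and $X(\cdot,a_j)$ converges locally uniformly on $[0,t_0)$. The limit $x(t)$ is continuous and tends to $x_0$ as $t\uparrow t_0$.

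Suppose $a\in V_0$. By (ii), $T(a)=\lim T(a_j)\ge t_0$, and $x(t)=X(t,a)$. Since $(x_0,t_0)\notin\cV$, we must have $T(a)=t_0$ and $Z(a)=x_0$.

Otherwise $a\in\cF_0$, so $d(a_j,0)\to0$. For fixed $t<t_0$, the numbers $w(X(t,a_j),t)$ are bounded, by \eqref{twosided}. Then \eqref{back} shows that $d(X(t,a_j),t)\to0$. Hence $x(t)\in\cF_t$. Finally, by Fatou's lemma and \eqref{twosided},
$$
w_0(a)\le\liminf_j w_0(a_j)\le2k/t_0 .
$$
The theorem is proved. \qed

\medskip\noindent{\sl Proof of Corollary {\rm\ref{cor.wait}}.}
By \eqref{twosided} at $t=0$,
$$
c_0/w_0(a')\le T(a')\le2k/w_0(a')\qquad\text{for all }a'\in V_0 .
$$
The upper bound for $T_*$ follows from the lower semicontinuity of $w_0$. Now let $a$ be accessible, with $w_0(a)<\infty$. For $y\in\Sigma_0$, the ratio $|y-a|/|y-a_j|$ is bounded uniformly in $y$ and $j$. By dominated convergence $w_0(a_j)\to w_0(a)$, and the lower bound follows. \qed

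\section{Comments}

\noindent$\bullet$ {\sl The range of exponents.}
The lower bounds in \eqref{twosided} and in Corollary \ref{cor.wait} come from Proposition \ref{prop.life}, so they hold for all $0<s<1$. The upper bounds depend on Lemma \ref{lem.ric}, whose range cannot be enlarged by much. As $\omega\to\infty$, the middle term in \eqref{goal} is asymptotic to $s(n-s)/\omega$, while the right side is asymptotic to $1/\omega$. So the symbol changes sign when $s(N+4-2s)>2$. Whether $T(a)\le C/w_0(a)$ remains true for such $s$ is left open.

\smallskip\noindent$\bullet$ {\sl Breakdown of classical solutions.}
Assume \eqref{range}. By \eqref{twosided}, $\Delta p$ becomes unbounded along every vacuum streamline. So the local classical solution of \cite{CJ} with smooth compactly supported data cannot be continued past the time $2k/\sup_{V_0}w_0$.

\smallskip\noindent$\bullet$ {\sl Further questions.}
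We have not addressed uniqueness, the optimal dimension in Theorem \ref{th.size}, or regularity of the free boundary beyond H\"older continuity.

\noindent{\bf Mathematics Subject Classification.} 35R35, 35K65, 35R11, 76S05.

\noindent{\bf Keywords.} Porous medium equation, fractional pressure, free boundary, waiting time.

\end{document}
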